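\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\bB{\mathbf B}\def\bC{\mathbf C}\def\bD{\mathbf D}\def\bG{\mathbf G}
\def\bH{\mathbf H}\def\bL{\mathbf L}\def\bM{\mathbf M}\def\bP{\mathbf P}
\def\bQ{\mathbf Q}\def\bT{\mathbf T}\def\bU{\mathbf U}\def\bY{\mathbf Y}
\def\cC{\mathcal C}\def\cE{\mathcal E}\def\cH{\mathcal H}\def\cI{\mathcal I}
\def\cK{\mathcal K}\def\cO{\mathcal O}\def\cR{\mathcal R}
\def\CC{\mathbb C}\def\RR{\mathbb R}
\def\GG{\mathrm{G}\Gamma_c}\def\RG{\mathrm{R}\Gamma_c}\def\sR{{}^*\!\mathcal R}
\def\wt{\widetilde}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
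\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title[Brou\'e's conjecture at good primes]{Deligne--Lusztig complexes and derived equivalences for finite reductive groups at good primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Brou\'e's abelian defect group conjecture, in its splendid form, for all blocks of all finite reductive groups at good non-defining primes $\ell\geqslant5$. For $\SO_{2n+1}(q)$, $\Sp_{2n}(q)$, $\SO^\pm_{2n}(q)$ and $\mathrm U_n(q)$ we prove it for every $q$ and every prime $\ell\nmid q$, linear or unitary. We first establish a Mackey filtration for the derived Deligne--Lusztig induction of cuspidal complexes from a $d$-split Levi subgroup. We then show that the Deligne--Lusztig complex of a block with central defect group extends to a splendid Rickard complex. The reduction theorem of Bonnaf\'e--Dat--Rouquier brings the general case to this one.
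\end{abstract}

\maketitle

\section*{Introduction}

The following conjecture compares a block of a finite group with a block of a local subgroup.

\begin{conjecture}[Brou\'e \cite{Br}]
An $\ell$-block of a finite group $G$ with an abelian defect group $D$ is derived equivalent to its Brauer correspondent in $N_G(D)$.
\end{conjecture}

Two methods have been applied to finite reductive groups in non-defining characteristic. The first uses categorical actions. With it, Chuang and Rouquier \cite{CR} settled the general linear groups, and Dudas, Varagnolo and Vasserot \cite{DVV} treated the unipotent blocks of unitary groups and of groups of types $B$ and $C$ at linear primes. Li, Liu and Zhang \cite{LLZ} obtained all blocks of $\SO_{2n+1}(q)$, provided that $q$ is odd and $\ell$ is linear, that is, $q$ has odd order modulo $\ell$. The linear prime case for $\Sp_{2n}(q)$ and $\mathrm O^\pm_{2n}(q)$ is announced in \cite{LSZ}.

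The second method, proposed by Brou\'e, uses the cohomology of Deligne--Lusztig varieties. It has been carried out for $\ell\mid q-1$ by Puig \cite{Pu}, and in the Coxeter case \cite{BR06,DR}. Recently Eteve \cite{Et} proved that the derived endomorphism algebra of the cohomology complex lies in degree zero, also with integral and modular coefficients, for a suitable root of the full twist and for certain non-extendable periodic elements. He leaves the application to Brou\'e's conjecture to later work.

\smallskip

Throughout, $\bG$ is a connected reductive group over $\overline{\mathbb F}_p$ with a Frobenius map $F$ defining an $\mathbb F_q$-structure. Bold letters denote algebraic groups, and $G=\bG^F$, $L=\bL^F$, etc. We fix a prime $\ell\neq p$ and an $\ell$-modular system $(K,\cO,k)$, with $K$ a sufficiently large finite extension of $\mathbb Q_\ell$. Our main result is the following.

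\begin{thmA}
Let $\ell$ be odd and good for $\bG$. If $\ell=3$, assume also that $G$ has no component of type ${}^3\!D_4$ and that the fundamental group of $[\bG,\bG]$ has order prime to $3$. Then every block of $\cO G$ with abelian defect groups is splendidly Rickard equivalent to its Brauer correspondent.
\end{thmA}

Such an equivalence gives derived equivalences over $\cO$ and over $k$. Theorem A covers all $\bG$ when $\ell\geqslant7$, and it covers special linear, special unitary and spin groups for all odd $\ell$. For the groups below no prime $\ell\neq p$ is excluded. In particular, both hypotheses of \cite[Theorem A]{LLZ} are removed.

\begin{thmB}
Let $G$ be one of $\SO_{2n+1}(q)$, $\Sp_{2n}(q)$, $\SO_{2n}^\pm(q)$, $\mathrm U_n(q)$ and $\GL_n(q)$, with $q$ arbitrary. Then the conclusion of Theorem A holds for every prime $\ell\nmid q$.
\end{thmB}

Both theorems rest on the following geometric form of the conjecture. Here $\bY_\bP$ is the Deligne--Lusztig variety of a parabolic subgroup $\bP$, and $\GG$ is Rickard's cohomology complex.

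\begin{thmC}
Let $\ell\neq p$ be any prime, and let $d$ be such that $\ell\mid\Phi_d(q)$. Let $b$ be a block of $\cO G$ with an abelian defect group $D$. Assume that
\begin{itemize}[leftmargin=8mm]
\item $\bL=C^\circ_\bG(D)$ is a $d$-split Levi subgroup and $D\leqslant Z(\bL)^\circ$, and
\item $C_G(Q)\leqslant C_\bG^\circ(Q)$ for all $Q\leqslant D$.
\end{itemize}
Let $(D,e)$ be a maximal $b$-subpair and $N=N_G(D,e)$. Then, for a suitable parabolic subgroup $\bP$ with Levi complement $\bL$, the complex $\GG(\bY_\bP,\cO)e$ extends, up to homotopy, to a complex inducing a splendid Rickard equivalence between $\cO Gb$ and $\cO Ne$.
\end{thmC}

The parabolic subgroup is cut out by the real part of an eigenvector of $F$, and applying $F$ amounts to rotating that vector. This description is familiar from \cite{BM97,DM14,HN}. We filter the endomorphism complex by Bruhat cells, as in \cite{DMR}, and compute the pieces in a Hecke category. The main observation is that the Wronskian of two rotating vectors can only decrease when a wall is crossed. This makes all the unwanted pieces vanish.

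The closest earlier work is \cite{Et}, which also passes from a Bruhat filtration to a calculation in the Hecke category. When $\bL$ is a torus, our Theorem \ref{thm:mackey} is in essence Eteve's theorem, and we claim no novelty for that case. The new points are the treatment of arbitrary $d$-split Levi subgroups with cuspidal coefficients, the identification of the endomorphism algebra with the local block, and the passage to all blocks. The extension and gluing arguments in Section \ref{sec:splendid} follow the pattern of \cite{Ri96,Rou,BDR}.

We do not prove the conjecture for every finite group of Lie type. The defining characteristic and the Suzuki and Ree groups are not considered. At the primes left out of Theorems A and B, we obtain only the blocks that satisfy the hypotheses of Theorem C.

\smallskip

In Section \ref{sec:hecke} we set up the Hecke categories and prove the Wronskian estimate. Section \ref{sec:mackey} contains the Mackey filtration and its application to blocks with central defect group. Theorem C is proved in Section \ref{sec:splendid}, and Theorems A and B in Section \ref{sec:broue}.

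\section{Hecke categories}\label{sec:hecke}

In this section $\bT$ is an $F$-stable maximal torus of $\bG$, and all Borel, parabolic and Levi subgroups contain $\bT$.

\subsection{Notation}
Let $W$ be the Weyl group and $V=Y(\bT)\otimes\RR$. Then $F$ acts on $V$ as $q\varphi$, with $\varphi$ of finite order. We fix a scalar product on $V$ invariant under $W$ and $\varphi$.

For $\xi_1,\dots,\xi_r\in V$, let $\bP(\xi_1,\dots,\xi_r)$ be the parabolic subgroup whose roots are those $\alpha$ for which $(\alpha(\xi_1),\dots,\alpha(\xi_r))$ is lexicographically non-negative. Its image under $F$ is $\bP(\varphi\xi_1,\dots,\varphi\xi_r)$. For $x\in V_\CC$, let $\bL(x)$ be the Levi subgroup whose roots are those vanishing on $x$. We write $\bU_\bP$ for the unipotent radical of $\bP$. If $\bP$ and $\bP'$ have the same Levi complement, we put $l(\bP,\bP')=\dim\bU_\bP/(\bU_\bP\cap\bU_{\bP'})$.

All sheaves are bounded constructible complexes of $k$-vector spaces. A sheaf is \emph{supported on} a set if its stalks outside that set vanish.

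\subsection{Standard objects}
Fix an integer $\nu$ prime to $p\ell$ and divisible by $|T'|_{\ell'}$ for every $F$-stable maximal torus $\bT'$. We assume that $k$ contains the $\nu$-th roots of unity. For a Borel subgroup $\bB$, let $\wt\bB\to\bB$ be the pullback of the $\nu$-th power map of $\bB/\bU_\bB$. The stack $\bG/\wt\bB$ is smooth and proper, with finite stabilizers of order prime to $p\ell$. Put
$$\cH(\bB,\bC)=D^b_c(\wt\bB\backslash\bG/\wt\bC,k),$$
and denote convolution $\cH(\bB,\bC)\times\cH(\bC,\bD)\to\cH(\bB,\bD)$ by juxtaposition. Let $\cH(\bB,\bC)_w$ consist of the objects supported on the cell $\bB w\bC$.

Let $\bH$ be the preimage of $\bB\cap\bC$ in $\wt\bB$, or equivalently in $\wt\bC$. We define $\cK(\bB,\bC)\in\cH(\bB,\bC)_1$ as the $!$-direct image of $k[l(\bB,\bC)]$ under $\mathrm{pt}/\bH\to\wt\bB\backslash\bG/\wt\bC$. Then $\cK(\bB,\bB)$ is the unit object. If $\bB$ and $\bB'$ are adjacent and $\alpha$ is the root of $\bB$ that is not a root of $\bB'$, we call $\bB\to\bB'$ a \emph{step removing} $\alpha$. For such a step, the following facts are standard.

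\begin{itemize}[leftmargin=12mm]
\item[(H1)] If no root changes sign twice along a sequence $\bB,\bC,\bD$ of Borel subgroups, then $\cK(\bB,\bC)\cK(\bC,\bD)\cong\cK(\bB,\bD)$.
\item[(H2)] The object $\cK(\bB,\bB')$ is invertible, and there is a distinguished triangle
$$\cK(\bB,\bB')\to\cK(\bB',\bB)^{-1}\to Z\to$$
with $Z$ supported on the closed cell $\bB s_\alpha\bB'$. Left (resp.\ right) convolution with $Z$ takes objects on the cell $w$ to objects on the cell $s_\alpha w$ (resp.\ $ws_\alpha$).
\item[(H3)] Convolution with $\cK(\bB,\bB')$ is an equivalence $\cH(\bB',\bC)_w\to\cH(\bB,\bC)_w$ if $w^{-1}\alpha$ is not a root of $\bC$. It is an equivalence $\cH(\bC,\bB)_w\to\cH(\bC,\bB')_w$ if $w\alpha$ is a root of $\bC$.
\end{itemize}

Indeed, decomposing by the characters of the $\nu$-torsion of $\bT$ gives the monodromic Hecke categories of \cite[\S\S2--3]{LY}, and the proofs there are valid over $k$. In (H1) and (H3) the multiplication map of the cells is an isomorphism. In (H2) the inverse is the $*$-extension from the open cell. This rank one calculation uses only that $\mathrm R\Gamma(\mathbb A^1,j_!k)=0$ for $j:\mathbb G_m\hookrightarrow\mathbb A^1$, and that a non-trivial Kummer sheaf on $\mathbb G_m$ has no cohomology. By (H1) and (H2), every $\cK(\bB,\bC)$ is invertible.

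\subsection{Levi subgroups}\label{ss:levi}
Let $\bP$ and $\bP'$ have the same Levi complement $\bL$, and let $\bB_1,\bB_2$ be Borel subgroups of $\bL$. We write $\cH_\bL$ for the Hecke categories of $\bL$. Pulling back along $\bP\bP'\to\bL$, extending by zero and shifting by $[l(\bP,\bP')]$ defines
$$\iota_{\bP,\bP'}:\cH_\bL(\bB_1,\bB_2)\to\cH(\bB_1\bU_\bP,\bB_2\bU_{\bP'}).$$
This is an equivalence onto the objects supported on $\bP\bP'$. The functor $\iota_{\bP,\bP}$ respects convolution and the objects $\cK$, and the definitions give
\begin{equation}\label{eq:iota}
\iota_{\bP,\bP}(A)\,\cK(\bB_2\bU_\bP,\bB_2\bU_{\bP'})\cong\iota_{\bP,\bP'}(A)\cong\cK(\bB_1\bU_\bP,\bB_1\bU_{\bP'})\,\iota_{\bP',\bP'}(A).
\end{equation}
Hence, for any Borel subgroups $\bC\subset\bP$ and $\bC'\subset\bP'$, right convolution with $\cK(\bC,\bC')$ is an equivalence from the objects supported on $\bP$ to those supported on $\bP\bP'$.

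\subsection{The Wronskian}\label{ss:wronskian}
Fix $\omega\in[0,\pi]$, vectors $x,y\in V_\CC$ and a regular vector $z\in V$. Put
$$a(t)=\re(e^{it}x),\qquad b(t)=\re(e^{it}y).$$
We call $t$ \emph{critical for $x$} if $\alpha(a(t))=0$ for some root with $\alpha(x)\ne0$. Assume that $0$ and $\omega$ are critical for neither $x$ nor $y$, and that no $t$ is critical for both. For non-critical $t$ define the Borel subgroups
$$\bB_t=\bP(a(t),b(t),z),\qquad\bC_t=\bP(b(t),a(t),z).$$
Since $\omega\leqslant\pi$, each root changes sign at most once along each of these families as $t$ runs through $[0,\omega]$.

For $w\in W$ put
$$\Wr(w)=\langle a(t),w\dot b(t)\rangle-\langle\dot a(t),wb(t)\rangle.$$
This does not depend on $t$, because $\ddot a=-a$ and $\ddot b=-b$. It is constant on each double coset $W_{\bL(x)}wW_{\bL(y)}$. In each category $\cH(\bB,\bC)$, let $\cI$ be the thick subcategory of objects supported on the cells $w$ with $\Wr(w)<\Wr(1)$. We write $\equiv$ for isomorphism in the Verdier quotient by $\cI$.

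\begin{proposition}\label{prop:transport}
We have $\cK(\bB_0,\bB_\omega)\,\cK(\bB_\omega,\bC_\omega)\,\cK(\bC_0,\bC_\omega)^{-1}\equiv\cK(\bB_0,\bC_0)$.
\end{proposition}

\begin{proof}
Fix a critical time $t\in(0,\omega)$, and write $a,\dot a,b,\dot b$ for the values at $t$. Let $\bB_-,\bC_-$ and $\bB_+,\bC_+$ be the Borel subgroups just before and just after $t$. By (H1), it suffices to show that the functor
$$X\mapsto\cK(\bB_-,\bB_+)\,X\,\cK(\bC_-,\bC_+)^{-1}$$
preserves $\cI$ and sends $\cK(\bB_+,\bC_+)$ to $\cK(\bB_-,\bC_-)$ modulo $\cI$. We factor it along minimal galleries from $\bB_-$ to $\bB_+$ and from $\bC_-$ to $\bC_+$. These galleries stay in $\bP(a)$ and $\bP(b)$, respectively.

A step $\bB\to\bB'$ of the first gallery removes a root $\alpha$ with $\alpha(a)=0$ and $\alpha(\dot a)\leqslant0$. With $c_\alpha>0$ depending only on $\alpha$, we have
\begin{equation}\label{eq:left}
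\Wr(s_\alpha w)-\Wr(w)=c_\alpha\,\alpha(\dot a)\,\alpha(wb).
\end{equation}
Let $X\in\cH(\bB',\bC)_w$ with $\bC\subset\bP(b)$. By (H2) and (H3), the object $\cK(\bB,\bB')X$ is supported on the cells $w$ and $s_\alpha w$, and the second occurs only if $w^{-1}\alpha$ is a root of $\bC$. In that case $\alpha(wb)\geqslant0$, so $\Wr(s_\alpha w)\leqslant\Wr(w)$.

A step $\bC\to\bC'$ of the second gallery removes a root $\beta$ with $\beta(b)=0$ and $\beta(\dot b)\leqslant0$, and
\begin{equation}\label{eq:right}
\Wr(ws_\beta)-\Wr(w)=-c_\beta\,\beta(\dot b)\,\beta(w^{-1}a).
\end{equation}
Let $X\in\cH(\bB,\bC')_w$ with $\bB\subset\bP(a)$. The object $X\cK(\bC,\bC')^{-1}$ is supported on the cells $w$ and $ws_\beta$, and the second occurs only if $w\beta$ is not a root of $\bB$. In that case $\beta(w^{-1}a)\leqslant0$, so $\Wr(ws_\beta)\leqslant\Wr(w)$. Thus every step preserves $\cI$.

\smallskip
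\textbf{Case 1: $t$ is critical for $x$.} Here $\bB_\pm=\bP(a,\pm\dot a,b,z)$ and $\bC_\pm=\bP(b,a,\pm\dot a,z)$. We take the first gallery through $\bB^1=\bP(a,b,-\dot a,z)$ and then $\bB^2=\bP(a,b,\dot a,z)$.

A step $\bB\to\bB'$ between $\bB^2$ and $\bB_+$ removes a root with $\alpha(\dot a)<0<\alpha(b)$. By (H1), $\cK(\bB',\bB)^{-1}\cK(\bB',\bC_+)\cong\cK(\bB,\bC_+)$. By (H2), this differs from $\cK(\bB,\bB')\cK(\bB',\bC_+)$ by an object on the cell $s_\alpha$, which lies in $\cI$ by \eqref{eq:left}. Hence
$$\cK(\bB^2,\bB_+)\cK(\bB_+,\bC_+)\equiv\cK(\bB^2,\bC_+).$$
The groups $\bB^1,\bB^2$ differ only in roots of $\bL(y)$, and so do $\bC_-,\bC_+$. On these roots $\bB^1$ agrees with $\bC_-$, and $\bB^2$ with $\bC_+$. So (H1) gives
$$\cK(\bB^1,\bB^2)\cK(\bB^2,\bC_+)\cong\cK(\bB^1,\bC_+)\cong\cK(\bB^1,\bC_-)\cK(\bC_-,\bC_+).$$
Finally, the roots removed between $\bB_-$ and $\bB^1$ satisfy $\alpha(b)<0$. Therefore $\cK(\bB_-,\bB^1)\cK(\bB^1,\bC_-)\cong\cK(\bB_-,\bC_-)$, which completes this case.

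\smallskip
\textbf{Case 2: $t$ is critical for $y$.} Here $\bB_\pm=\bP(a,b,\pm\dot b,z)$ and $\bC_\pm=\bP(b,\pm\dot b,a,z)$. We take the second gallery through $\bC^1=\bP(b,a,-\dot b,z)$ and then $\bC^2=\bP(b,a,\dot b,z)$. As above, (H1) gives
\begin{align*}
\cK(\bB_+,\bC_+)&\cong\cK(\bB_+,\bC^2)\cK(\bC^2,\bC_+),\\
\cK(\bB_-,\bB_+)\cK(\bB_+,\bC^2)&\cong\cK(\bB_-,\bC^1)\cK(\bC^1,\bC^2).
\end{align*}
A step $\bC\to\bC'$ between $\bC_-$ and $\bC^1$ removes a root with $\beta(\dot b)<0$ and $\beta(a)<0$. Then $\cK(\bB_-,\bC')\cK(\bC',\bC)\cong\cK(\bB_-,\bC)$. This differs from $\cK(\bB_-,\bC')\cK(\bC,\bC')^{-1}$ by an object on the cell $s_\beta$, which lies in $\cI$ by \eqref{eq:right}. Hence $\cK(\bB_-,\bC^1)\cK(\bC_-,\bC^1)^{-1}\equiv\cK(\bB_-,\bC_-)$, as required.
\end{proof}

\section{A Mackey filtration}\label{sec:mackey}

Fix $d$ with $\ell\mid\Phi_d(q)$. Put $\omega=0$ if $d=1$ and $\omega=2\pi/d$ otherwise, and let $\zeta=e^{i\omega}$.

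\subsection{$\zeta$-parabolic subgroups}
Let $\bT$ be an $F$-stable maximal torus. Let $x\in V_\CC$ satisfy $\varphi x=\zeta x$, and suppose that $0$ is not critical for $x$. We call $\bP=\bP(\re x)$, together with its Levi complement $\bL=\bL(x)$, a \emph{$\zeta$-parabolic subgroup}. The groups $\bL$ obtained in this way are exactly the $d$-split Levi subgroups. Since $x\in Y(Z(\bL)^\circ)\otimes\CC$, we may replace $\bT$ by any $F$-stable maximal torus of $\bL$. Note that $\varphi a(t)=a(t+\omega)$.

With $\bU=\bU_\bP$, let
$$\bY_\bP=\{g\bU\in\bG/\bU\mid g^{-1}F(g)\in\bU F(\bU)\}.$$
Rickard's complex $\GG(\bY_\bP,\cO)$ is a bounded complex of $\ell$-permutation $(\cO G,\cO L)$-bimodules, projective on each side, that represents $\RG(\bY_\bP,\cO)$; see \cite{Ri94} and \cite[\S2]{BDR}. We put
$$\cR_\bP=\GG(\bY_\bP,k)[l(\bP,F\bP)]\otimes_{kL}-:D^b(kL)\to D^b(kG).$$
The dual complex defines a functor $\sR_\bP$, which is both left and right adjoint to $\cR_\bP$. Both functors preserve perfect complexes.

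Suppose that $\bP'$ is a $\zeta$-parabolic subgroup of $\bL$, defined by $x'$. Then $\bP'\bU$ is the $\zeta$-parabolic subgroup of $\bG$ defined by $x+\varepsilon x'$ for small $\varepsilon>0$. By transitivity of induction \cite{BR03}, $\cR_\bP\cR_{\bP'}\cong\cR_{\bP'\bU}$.

We call $E\in D^b(kG)$ \emph{cuspidal} if $\sR_\bP E=0$ for every $\zeta$-parabolic subgroup $\bP\neq\bG$.

\begin{lemma}\label{lem:indep}
Up to homotopy equivalence, $\GG(\bY_\bP,\cO)$ does not depend on the $\zeta$-parabolic subgroup $\bP$ with Levi complement $\bL$. In particular, ${}^\gamma(\sR_\bP X)\cong\sR_\bP X$ for all $\gamma\in N_G(\bL)$ and $X\in D^b(kG)$.
\end{lemma}

\begin{proof}
For $d=1$ this is the independence of Harish-Chandra induction from the parabolic subgroup \cite{HL}. For $d>1$ we use the cyclic shifts of \cite{BM97,DM14}.

The subgroups $\bP$ correspond to the chambers cut out by the real hyperplanes $\re\alpha=0$ in the $\zeta$-eigenspace of $Y(Z(\bL)^\circ)\otimes\CC$. It suffices to compare two adjacent chambers. Let $x$ be a generic point of their common wall. Then $\bL(x)=\bL$, and the two subgroups are $\bP(a(-\varepsilon))$ and $\bP(a(\varepsilon))$ for small $\varepsilon>0$. Let $\bU_t$ be the unipotent radical of $\bP(a(t))$. No root changes sign twice on $[-\varepsilon,\omega-\varepsilon]$ or on $[\varepsilon,\omega+\varepsilon]$. So the two varieties are isomorphic to
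\begin{gather*}
\{(g\bU_{-\varepsilon},g'\bU_\varepsilon)\mid g^{-1}g'\in\bU_{-\varepsilon}\bU_\varepsilon,\ g'^{-1}F(g)\in\bU_\varepsilon\bU_{\omega-\varepsilon}\},\\
\{(g'\bU_\varepsilon,g''\bU_{\omega-\varepsilon})\mid g'^{-1}g''\in\bU_\varepsilon\bU_{\omega-\varepsilon},\ g''^{-1}F(g')\in\bU_{\omega-\varepsilon}\bU_{\omega+\varepsilon}\}.
\end{gather*}
The map $(g,g')\mapsto(g',F(g))$ is an equivariant universal homeomorphism between them. It therefore identifies their \'etale sites and their complexes $\GG$.

The last assertion follows because ${}^\gamma\bP$ is $\zeta$-parabolic and ${}^\gamma X\cong X$.
\end{proof}

\subsection{The horocycle transform}
We write $/_{\!F}$ for quotients by the action $h\cdot g=hgF(h)^{-1}$. By Lang's theorem, $\bG/_{\!F}\bG=\mathrm{pt}/G$, so sheaves on this stack form $D^b(kG)$. Up to the shift $[l(\bP,F\bP)]$, the functor $\cR_\bP$ is pullback followed by $!$-direct image along
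$$\bL/_{\!F}\bL\leftarrow\bP F(\bP)/_{\!F}\bP\to\bG/_{\!F}\bG.$$

For a Borel subgroup $\bC$ consider
$$\bG/_{\!F}\bG\xleftarrow{\ \pi\ }\bG/_{\!F}\wt\bC\xrightarrow{\ c\ }\wt\bC\backslash\bG/F\wt\bC.$$
Here $\pi$ is proper, and $c$ is smooth and representable of relative dimension $\dim\bC$. Hence $\Gamma=\pi_*c^*:\cH(\bC,F\bC)\to D^b(kG)$ has the left adjoint $h=c_!\pi^*[2\dim\bC]$. If $\bC'={}^g\bC$, we identify $\cH(\bC,F\bC)$ with $\cH(\bC',F\bC')$ through $u\mapsto guF(g)^{-1}$. This is compatible with $\Gamma$ and $h$. We use the same letters for the corresponding functors of Levi subgroups.

\begin{lemma}\label{lem:horo}
Let $\bP$ be a $\zeta$-parabolic subgroup with Levi complement $\bL$.
\begin{itemize}[leftmargin=8mm]
\item[(a)] If $\bB_1$ is a Borel subgroup of $\bL$ and $A\in\cH_\bL(\bB_1,F\bB_1)$, then $\Gamma(\iota_{\bP,F\bP}A)\cong\cR_\bP\Gamma(A)$.
\item[(b)] For $E\in D^b(kL)$, the object $h(\cR_\bP E)$ is an iterated extension of pieces indexed by the $\bP$-orbits of Borel subgroups of $\bG$. Let $\bC$ contain an $F$-stable maximal torus of $\bL$, and put $\bB=(\bC\cap\bL)\bU_\bP$. Then the piece of the orbit of $\bC$, viewed in $\cH(\bC,F\bC)$, is
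$$\cK(\bC,\bB)\ \iota_{\bP,F\bP}(hE)\ \cK(F\bB,F\bC).$$
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is proper base change.

For (b), base change shows that $\pi^*\cR_\bP E$ is the $!$-direct image of $E[l(\bP,F\bP)]$ from the fibre product of $\bP F(\bP)/_{\!F}\bP$ and $\bG/_{\!F}\wt\bC$ over $\bG/_{\!F}\bG$. This fibre product maps to $\bP\backslash\bG/\bC$, and we stratify it accordingly. The stratum of the orbit of $\bC$ is $\bP F(\bP)/_{\!F}\bH$, where $\bH$ is the preimage in $\wt\bC$ of $\bP\cap\bC=\bB\cap\bC$. With $\bB_1=\bC\cap\bL$, there is a commutative square
$$\begin{array}{ccc}
\bP F(\bP)/_{\!F}\bH&\longrightarrow&\bL/_{\!F}\wt\bB_1\\
\downarrow&&\downarrow\\
\bH\backslash\bP F(\bP)/F\bH&\longrightarrow&\wt\bB_1\backslash\bL/F\wt\bB_1.
\end{array}$$
The map from the upper left corner to the fibre product is a fibration in affine spaces of dimension $\dim\bH-\dim\bB_1$. So the $!$-direct image of $E[l(\bP,F\bP)+2\dim\bC]$ under the left vertical map is the pullback of $\iota_{\bP,F\bP}(hE)$, shifted by $2\dim\bC-2\dim\bH=2l(\bB,\bC)$. It remains to push forward to $\wt\bC\backslash\bG/F\wt\bC$. Pullback followed by $!$-direct image along
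$$\wt\bB\backslash\bG/F\wt\bB\leftarrow\bH\backslash\bG/F\bH\to\wt\bC\backslash\bG/F\wt\bC,$$
shifted by $2l(\bB,\bC)$, is convolution with $\cK(\bC,\bB)$ on the left and $\cK(F\bB,F\bC)$ on the right.
\end{proof}

\subsection{The filtration}
Let $\bP$ be a $\zeta$-parabolic subgroup, defined by $x$, with Levi complement $\bL$. Fix an $F$-stable maximal torus $\bT_*$ in an $F$-stable Borel subgroup $\bB_*$ of $\bL$. Every coset in $N_G(\bL)/L$ has a representative normalizing $(\bT_*,\bB_*)$.

\begin{theorem}\label{thm:mackey}
Let $E\in D^b(kL)$ be cuspidal, and let $E'=\Gamma(A)$ with $A\in\cH_\bL(\bB_*,\bB_*)$. Then for all $i\in\mathbb Z$,
$$\dim\Hom^i(\cR_\bP E,\cR_\bP E')\leqslant\sum_{\gamma\in N_G(\bL)/L}\dim\Hom^i(E,{}^\gamma E').$$
\end{theorem}

\begin{proof}
Put $A_*=\iota_{\bP,F\bP}(A)$. By Lemma \ref{lem:horo}(a), the space on the left is $\Hom^i(h\cR_\bP E,A_*)$. We compute the contribution $\Hom^\bullet(S,A_*)$ of each piece $S$ in Lemma \ref{lem:horo}(b). Let $y_*=e^{i\eta}x$ with $\eta>0$ small and generic. Then $y_*$ also defines $\bP$, and no time is critical for both $x$ and $y_*$.

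\smallskip
\textbf{Step 1: a formula for the contribution.} Suppose that the orbit contains a Borel subgroup $\bC$ with the following data: an $F$-stable maximal torus $\bT\subset\bC\cap\bL$, a conjugate $y\in V_\CC$ of $y_*$, and $n\in N_\bG(\bT)$. Putting $\bQ=\bP(\re y)$ and $y'=\zeta^{-1}\varphi(y)$, we require that
\begin{equation}\label{eq:data}
\bC\subset\bQ,\qquad ny'=y,\qquad A_*\in\cH(\bC,F\bC)\text{ is supported on }\bQ nF(\bQ).
\end{equation}
Let $\bQ'=\bP(\re y')$, so that $\bQ n=n\bQ'$. Choose $z$ in the chamber of $\bC$. Let $\bB_t,\bC_t$ be the families of \S\ref{ss:wronskian} for $(x,y,z)$, and let $\bB'_t,\bC'_t$ be those for $(x,y',\varphi z)$. Then $\bB_0=(\bC\cap\bL)\bU_\bP$, $F\bB_0=\bB'_\omega$ and $F\bC_0=\bC'_\omega$.

By (H1) we have $\cK(\bC,\bB_0)\cong\cK(\bC,\bC_0)\cK(\bC_0,\bB_0)$, and similarly for $\cK(F\bB_0,F\bC)$. Move the invertible factors $\cK(\bC,\bC_0)$ and $\cK(F\bC_0,F\bC)$ to the second argument of $\Hom$. They and their inverses are supported on $\bQ$ and $F(\bQ)$, so the second argument remains supported on $\bQ nF(\bQ)=n\bQ'F(\bQ)$. By \S\ref{ss:levi} it has the form $A''\cK(\bC'_0,\bC'_\omega)$, with $A''$ supported on the closed set $\bQ n$. Likewise
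$$\iota_{\bP,F\bP}(hE)\cong A'\,\cK(\bB'_0,\bB'_\omega)$$
with $A'$ supported on $\bP$. The contribution is therefore
\begin{equation}\label{eq:contribX}
\Hom^\bullet\bigl(\cK(\bC_0,\bB_0)A'X,\ A''\bigr),\qquad X=\cK(\bB'_0,\bB'_\omega)\cK(\bB'_\omega,\bC'_\omega)\cK(\bC'_0,\bC'_\omega)^{-1}.
\end{equation}

Regard the first expression in \eqref{eq:contribX} as a cohomological functor of $X$. Since $\cK(\bC_0,\bB_0)A'$ is supported on $\bQ\bP$, this functor kills every $X$ whose stalks on $\bP\bQ n=\bP n\bQ'$ vanish. Now $\varphi$ is an isometry carrying the pair $(x,y)$ to $(\zeta x,\zeta y')$, so the pairs $(x,y)$ and $(x,y')$ have the same Wronskian. As $y=ny'$, this says that $\Wr(n)=\Wr(1)$ for the pair $(x,y')$. Thus the functor kills $\cI$. By Proposition \ref{prop:transport}, the contribution is
\begin{equation}\label{eq:contrib}
\Hom^\bullet\bigl(\cK(\bC_0,\bB_0)\,A'\,\cK(\bB'_0,\bC'_0),\ A''\bigr),
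\end{equation}
and it vanishes unless $\bP n\bQ'=\bP\bQ'$, that is, unless $y\in W_\bL\,y'$.

\smallskip
\textbf{Step 2: only rational double cosets contribute.} Every orbit contains a group $\bC={}^{\dot v}(\bB_*\bU_\bP)$ with $\dot v\in N_\bG(\bT_*)$. Then \eqref{eq:data} holds with $\bT=\bT_*$, $y=vy_*$, $y'=F(v)y_*$ and $n=\dot vF(\dot v)^{-1}$. If the contribution is non-zero, then $v\in W_\bL F(v)W_\bL$ by Step 1. So $\bL\dot v\bL$ is $F$-stable, and by Lang's theorem it contains an element $\gamma\in G$.

Put $y={}^\gamma y_*$, $\bQ={}^\gamma\bP$ and $\bM={}^\gamma\bL$. The group $\bL\cap\bM$ is an $F$-stable Levi subgroup of $\bG$. Choose in it an $F$-stable maximal torus $\bT$ contained in an $F$-stable Borel subgroup $\bB_1$. Our orbit contains a Borel subgroup $\bC\subset\bQ$ with $\bC\cap\bL\cap\bM=\bB_1$. For this choice \eqref{eq:data} holds with $y'=y$ and $n=1$. Since $z$ and $\varphi z$ both define $\bB_1$, we have $\bB'_t=\bB_t$ and $\bC'_t=\bC_t$.

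\smallskip
\textbf{Step 3: the case $\bM\neq\bL$.} Here $\bL\cap\bQ$ is a proper $\zeta$-parabolic subgroup of $\bL$. Write $A'=\iota_{\bP,\bP}(A'_1)$. By \eqref{eq:iota},
$$A'_1\,\cK(\bB_0\cap\bL,\bB_\omega\cap\bL)\cong hE.$$
Let $A_2$ be the restriction of $A'_1$ to the closed subset $\bL\cap\bQ$. Then
$$\Hom(A'_1,A_2)=\Hom\bigl(E,\Gamma(A_2\,\cK(\bB_0\cap\bL,\bB_\omega\cap\bL))\bigr).$$
By \S\ref{ss:levi} and Lemma \ref{lem:horo}(a) for $\bL$, the last complex lies in the image of $\cR_{\bL\cap\bQ}$. As $E$ is cuspidal, $\Hom(A'_1,A_2)=0$, and so $A_2=0$.

Thus $A'$ is supported on cells $w\in W_\bL\setminus W_\bM$. For such $w$ we have $\bC_0\bB_0w\bB_0=\bC_0w\bB_0$, because $\bC_0\bB_0=\bC_0\bU_\bP$. The set $\bC_0w\bB_0\bC_0$ does not meet $\bQ$, since otherwise $w\in\bQ\bB_0$ and hence $w\in W_\bM$. So the first argument of \eqref{eq:contrib} vanishes on $\bQ$, and the contribution is zero.

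\smallskip
\textbf{Step 4: the case $\bM=\bL$.} The double cosets in question correspond to the elements of $N_G(\bL)/L$, and each gives a single orbit. We take $(\bT,\bB_1)=(\bT_*,\bB_*)$ and choose $\gamma$ normalizing this pair. Then $\bB_0=\bB_*\bU_\bP$ and $\bC=\bC_0=\bB_*\bU_\bQ$. Moreover $A'=\iota_{\bP,\bP}(hE)$ and $A''=\iota_{\bQ,\bQ}({}^\gamma A)$. By \eqref{eq:iota}, the first argument of \eqref{eq:contrib} is
$$\iota_{\bQ,\bQ}(hE)\,\cK(\bC_0,\bB_0)\,\cK(\bB_0,\bC_0).$$
Let $\bH$ be the preimage of $\bB_0\cap\bC_0$, and $l=l(\bB_0,\bC_0)$. The product of the last two factors is the $!$-direct image of $k[2l]$ from $\bH\backslash\wt\bB_0/\bH$. Since $\bB_0\cap\bQ=\bB_0\cap\bC_0$, the part of this stack over $\bQ$ is $\mathrm{pt}/\bH$. As $\wt\bC_0/\bH$ is an affine space of dimension $l$, the restriction of the product to $\bQ$ is the unit object. The contribution is therefore $\Hom^\bullet(hE,{}^\gamma A)=\Hom^\bullet(E,{}^\gamma E')$.

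The theorem follows from the long exact sequences of the filtration.
\end{proof}

We shall apply the theorem to one particular $E'$. For $w\in W_\bL$, let $A_w\in\cH_\bL(\bB_*,\bB_*)$ be the right translate of $\cK(\bB_*,{}^w\bB_*)$ by $\dot w$. Let $\bY(\dot w)$ be the usual Deligne--Lusztig variety of $\bL$. Up to a shift, $\Gamma(A_w)$ is the compactly supported cohomology of the quotient stack of $\bY(\dot w)$ by $\bT_*^{wF}$, acting through $t\mapsto t^\nu$. By the choice of $\nu$, this is $\RG(\bY(\dot w)/(\bT_*^{wF})_\ell,k)$. Put
$$\Theta=\bigoplus_{w\in W_\bL}\Gamma(A_w),\qquad\mu(X)=\sum_i\dim\Hom^i(X,\Theta)$$
for a perfect complex $X$ of $kL$-modules. The complex $\Theta$ is stable under $N_G(\bL)$, and $\mu(X)$ is finite.

The complexes $\RG(\bY(\dot w),k)$ are iterated extensions of shifts of the $\Gamma(A_w)$. They generate the category of perfect complexes, by \cite[Theorem A]{BR03}. Hence $\mu(X)>0$ whenever $X\neq0$. For $E$ perfect and cuspidal, Theorem \ref{thm:mackey} gives
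\begin{equation}\label{eq:bound}
\dim\Hom^i(\sR_\bP\cR_\bP E,\Theta)\leqslant|N_G(\bL):L|\,\dim\Hom^i(E,\Theta)\qquad(i\in\mathbb Z).
\end{equation}

\subsection{Blocks with central defect group}
Cuspidality of a character does not formally imply cuspidality of a complex, because the cohomology might cancel in the Euler characteristic. The bound \eqref{eq:bound} rules this out.

\begin{proposition}\label{prop:cusp}
Let $e$ be a block of $G$ with defect group $D\leqslant Z(\bG)^\circ$. Then the projective $kGe$-modules are cuspidal.
\end{proposition}

\begin{proof}
The algebra $kGe$ is a matrix algebra over $kD$. Let $\Pi$ be its indecomposable projective module. Suppose that $\Pi$ is not cuspidal. Choose a $\zeta$-parabolic subgroup $\bP\ne\bG$ with $E=\sR_\bP\Pi\neq0$, whose Levi complement $\bL$ has minimal dimension. Then $E$ is perfect, and it is cuspidal by transitivity.

Let $J=\RHom(\Pi,\cR_\bP E)\cong\RHom(E,E)$. This is a perfect complex of $kD$-modules, and $e\cR_\bP E\cong\Pi\otimes^{\mathrm L}_{kD}J$. The left and right actions of $D$ on $\bY_\bP$ agree, so $E\otimes^{\mathrm L}_{kD}J$ is a direct summand of $\sR_\bP\cR_\bP E$. Let $m$ be the highest degree of the cohomology of $J$, and let $i_0$ be the lowest degree of $\Hom^\bullet(E,\Theta)$. Since $kD$ is local, the complex
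$$\RHom(E\otimes^{\mathrm L}_{kD}J,\Theta)\cong\RHom_{kD}(J,\RHom(E,\Theta))$$
has non-zero cohomology in degree $i_0-m$. By \eqref{eq:bound}, $m\leqslant0$. Since $kL$ is symmetric and $E$ is perfect, $\Hom^i(E,E)$ is dual to $\Hom^{-i}(E,E)$. So $J$ lies in degree zero, and its Euler characteristic is $\dim\End(E)>0$. Consequently the virtual projective character of $E$ is non-zero. Up to sign it is ${}^*\!R^\bG_\bL(\Xi)$, where $\Xi$ is the character of the projective lift of $\Pi$.

We now show that ${}^*\!R^\bG_\bL(\Xi)=0$. Choose $\chi\in\Irr(e)$ in a Lusztig series labelled by an $\ell'$-element \cite[Theorem 9.12]{CE}. Then $\Xi=|D|\chi$ on $\ell$-regular elements. The order of $(Z(\bL)^\circ/Z(\bG)^\circ)^F$ is divisible by $\Phi_d(q)$, hence by $\ell$. So $Z(\bL)^{\circ F}$ contains an $\ell$-element $z\notin D$. The constituents of ${}^*\!R^\bG_\bL(\chi)$ lie in $\ell'$-series, so $z$ is in their kernels.

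By the character formula \cite[Proposition 12.2]{DM}, the value of ${}^*\!R^\bG_\bL(\chi)$ at $g$ involves only values of $\chi$ at elements with the same semisimple part as $g$. For $g\in L$ of order prime to $\ell$ we obtain
$${}^*\!R^\bG_\bL(\Xi)(g)=|D|\,{}^*\!R^\bG_\bL(\chi)(g)=|D|\,{}^*\!R^\bG_\bL(\chi)(zg)=0,$$
because $\chi$ vanishes on the elements whose $\ell$-part is not in $D$. A virtual projective character that vanishes on $\ell$-regular elements is zero. This contradiction proves the proposition.
\end{proof}

\section{Splendid equivalences}\label{sec:splendid}

In this section we keep the hypotheses and notation of Theorem C. Thus $C_G(D)=L$, and $e$ is a block of $L$ with defect group $D$. Since $D$ is the Sylow $\ell$-subgroup of $Z(\bL)^{\circ F}$, we have $N_G(D)=N_G(\bL)$. The inertial quotient $N/L$ has order prime to $\ell$, and $e$ is also a block of $N$. Let $\bP$ be any $\zeta$-parabolic subgroup with Levi complement $\bL$, and let $\cC$ be the complex $\GG(\bY_\bP,\cO)e$ with its contractible summands removed.

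\subsection{Brauer quotients}
We view bimodules as modules for direct products, and write $X(S)$ for the Brauer quotient of $X$ at an $\ell$-subgroup $S$. We use the following known results.

\begin{itemize}[leftmargin=12mm]
\item[(B1)] The terms of $\cC$ have vertices in $\Delta D$. For $Q\leqslant D$, the complex $\cC(\Delta Q)$ is homotopy equivalent to $\GG(\bY,k)e$, where $\bY$ is the Deligne--Lusztig variety of $C_\bG(Q)$ for the parabolic subgroup $C_\bP(Q)$; see \cite{Ri94} and \cite[\S3]{BDR}. In particular, $\cC(\Delta D)\simeq kLe$.
\item[(B2)] A bounded complex of $\ell$-permutation modules is contractible if all its Brauer quotients are acyclic \cite{Bo}.
\item[(B3)] Let $X$ be a bounded complex of $\ell$-permutation $(G,N)$-bimodules with twisted diagonal vertices. For embeddings $\theta:Q\to G$ and $\psi:Q\to N$ of an $\ell$-subgroup $Q\leqslant N$, let $X(\theta,\psi)$ be the Brauer quotient at $\{(\theta(u),\psi(u))\mid u\in Q\}$. Then the Brauer quotient of $\End^\bullet_{\cO G}(X)$ at the graph of $\psi$ is
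$$\bigoplus_\theta\Hom^\bullet_{kC_G(\theta Q)}\bigl(X(\theta,\mathrm{id}),X(\theta,\psi)\bigr),$$
where $\theta$ runs over the embeddings up to $G$-conjugacy; see \cite[\S4]{Ri96} and \cite{BP}.
\end{itemize}

The bimodule $kLe$ is indecomposable. So (B1) gives a decomposition $\cC=\cC_0\oplus\cC_1$ in which $\cC_0$ is indecomposable, $\cC_0(\Delta D)\simeq kLe$ and $\cC_1(\Delta D)\simeq0$. The complex $\cC_0$ belongs to a single block $b'$ of $G$. We have $\mathrm{Br}_D(b')e\ne0$, and so $b'=b$.

\subsection{The action of $N$}

\begin{lemma}\label{lem:extend}
The complex $\cC_0$ extends to a complex of $(\cO G,\cO N)$-bimodules.
\end{lemma}

\begin{proof}
The ring $\Lambda$ of chain endomorphisms of $\cC_0$ is local. Its action on $H^0(\cC_0(\Delta D))=kLe$ gives a homomorphism $\Lambda\to Z(kLe)\to k$, whose kernel is the radical $J(\Lambda)$.

For $n\in N$, the twist of $\cC$ by $(n,n)$ is the complex attached to ${}^n\bP$. By Lemma \ref{lem:indep} it is isomorphic to $\cC$. As $(n,n)$ normalizes $\Delta D$, the Krull--Schmidt theorem shows that $\cC_0$ is also stable. Hence $\cC_0$ has an automorphism $f$ that is semilinear for conjugation by $(n,n)$ on $G\times L$. On $kLe$, such an $f$ acts as conjugation by $n$ followed by multiplication by a unit of $Z(kLe)$.

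Let $\widehat N$ be the group of pairs $(n,f)$ for which this unit is congruent to $1$ modulo the radical. Rescaling $f$ shows that $\widehat N\to N$ is surjective, and its kernel is $1+J(\Lambda)$. The action of $\Delta L$ embeds $L$ as a normal subgroup of $\widehat N$. The quotient $\widehat N/L$ is an extension of the $\ell'$-group $N/L$ by the pro-$\ell$ group $1+J(\Lambda)$, so it splits by the Schur--Zassenhaus theorem. A splitting extends the action of $G\times L$ to $(G\times L)\Delta N=G\times N$.
\end{proof}

We fix such an extension. Since $|N:L|$ is prime to $\ell$, its terms are $\ell$-permutation modules with vertices in $\Delta D$.

\begin{lemma}\label{lem:split}
The natural map $\cO Ne\to\End^\bullet_{\cO G}(\cC_0)$ is a split injection of complexes of $(\cO N,\cO N)$-bimodules.
\end{lemma}

\begin{proof}
For $f$ of degree zero put $\tau(f)=|G|^{-1}\sum_i(-1)^i\tr(f\mid\cC_0^i)$. This lies in $\cO$ because the terms are projective over $\cO G$, and it vanishes on boundaries. So $f\mapsto\sum_{n\in N}\tau(fn^{-1})n$ defines a morphism of complexes of bimodules $\End^\bullet_{\cO G}(\cC_0)\to\cO Ne$. Its composite with the natural map is multiplication by $c=\sum_n\tau(n^{-1})n\in Z(\cO Ne)$. We show that $c$ is a unit.

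For an irreducible character $\psi$ of $N$ or $L$ lying in $e$, let $m_\psi$ be the Euler characteristic of the tensor product of $\cC_0$ with a lattice affording $\psi$. For $\psi\in\Irr(N)$, the central character $\omega_\psi$ satisfies $m_\psi=|G:N|\psi(1)\omega_\psi(c)$. Hence, for $\chi\in\Irr(L)$ lying in $e$,
\begin{equation}\label{eq:mchi}
m_\chi=|G:N|\sum_\psi\langle\Ind_L^N\chi,\psi\rangle\,\psi(1)\,\omega_\psi(c).
\end{equation}

The number defined in the same way from $\cC$ is $R_\bL^\bG(\chi)(1)=\pm|G:L|_{p'}\chi(1)$, which has $\ell$-part $|G:D|_\ell$. The complex $\cC_1(\Delta D)$ is contractible, so the summands with vertex $\Delta D$ cancel in the alternating sum of the terms of $\cC_1$. A summand with vertex $\Delta Q$, where $Q<D$, yields a relatively $Q$-projective $\cO G$-lattice. Its rank is divisible by $|G:Q|_\ell$, hence by $\ell|G:D|_\ell$. It follows that $m_\chi$ has $\ell$-part $|G:D|_\ell=|G:N|_\ell\,\chi(1)_\ell$.

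Every $\psi(1)$ occurring in \eqref{eq:mchi} is a multiple of $\chi(1)$. So some $\omega_\psi(c)$ is a unit. As $Z(\cO Ne)$ is local, $c$ is a unit.
\end{proof}

Write $\End^\bullet_{\cO G}(\cC_0)=\cO Ne\oplus\mathcal X$.

\begin{proposition}\label{prop:acyclic}
The complexes $\mathcal X$ and $\cC_1$ are acyclic.
\end{proposition}

\begin{proof}
Let $\Pi=kLe$ and $E=\sR_\bP\cR_\bP\Pi$. By Proposition \ref{prop:cusp} applied to $\bL$, the module $\Pi$ is cuspidal. So \eqref{eq:bound} gives $\mu(E)\leqslant|N_G(\bL):L|\,\mu(\Pi)$. By Lemma \ref{lem:indep}, $E$ is stable under $N_G(\bL)$. The $|N_G(\bL):N|$ conjugates of $e$ therefore cut out summands of $E$ with the same value of $\mu$, and
$$\mu(eE)\leqslant|N:L|\,\mu(\Pi)=\mu(kNe).$$
On the other hand, $eE\cong k\otimes\End^\bullet_{\cO G}(\cC)$. This perfect complex of $kL$-modules has the direct summand
$$kNe\ \oplus\ (k\otimes\mathcal X)\ \oplus\ \bigl(k\otimes\End^\bullet_{\cO G}(\cC_1)\bigr).$$
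So $\mu$ vanishes on the last two terms, and they are acyclic. The result follows from Nakayama's lemma.
\end{proof}

\subsection{Proof of Theorem C}
For $Q\leqslant D$, let $b_Q$ be the block of $C_G(Q)$ with $(Q,b_Q)\leqslant(D,e)$. The group $C^\circ_\bG(Q)$ and its block $b_Q$ again satisfy the hypotheses of Theorem C, with the same $D$, $\bL$ and $e$, and with $\zeta$-parabolic subgroup $C_\bP(Q)$. By (B1) and Proposition \ref{prop:acyclic} for this group,
\begin{itemize}[leftmargin=8mm]
\item the cohomology of $\cC(\Delta Q)$ belongs to $b_Q$, and
\item the cohomology of $\End^\bullet_{kC_G(Q)}(\cC(\Delta Q))$ has total dimension $\dim kC_N(Q)e$.
\end{itemize}

In (B3) for $\cC_0$, only the class of the inclusion $\theta:Q\to G$ contributes, since the vertices lie in $\Delta D$. Taking $\psi=\mathrm{id}$ gives
$$\End^\bullet_{kC_G(Q)}(\cC_0(\Delta Q))\cong kC_N(Q)e\oplus\mathcal X(\Delta Q).$$
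Comparing dimensions shows that $\mathcal X(\Delta Q)$ and $\cC_1(\Delta Q)$ are acyclic. By (B2), $\cC_1$ is contractible.

The vertices of the terms of $\mathcal X$ are graphs of embeddings $\psi:Q\to D$ with $Q\leqslant D$. Suppose that the Brauer quotient of $\mathcal X$ at the graph of such a $\psi$ is not acyclic. By (B3), $\psi$ is conjugation by some $g\in G$, and there is a non-zero morphism from $\cC_0(\Delta Q)$ to a shift of ${}^{g^{-1}}\cC_0(\Delta({}^gQ))$ in $D^b(kC_G(Q))$. Hence ${}^gb_Q=b_{{}^gQ}$, so $\psi$ lies in the fusion system of $b$. As $D$ is abelian, $N$ controls this fusion system \cite{AB}. The graph of $\psi$ is thus conjugate to $\Delta Q$ in $N\times N$, which is a contradiction. By (B2), $\mathcal X$ is contractible.

We have shown that $\cC\simeq\cC_0$ and that $\End^\bullet_{\cO G}(\cC_0)\simeq\cO Ne$. Since $\cO Gb$ and $\cO Ne$ are indecomposable symmetric algebras, \cite[Theorem 2.1]{Ri96} shows that $\cC_0$ induces a Rickard equivalence between them. It is splendid by Lemma \ref{lem:extend} and (B1). \qed

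\section{Brou\'e's conjecture}\label{sec:broue}

Let $b$ be a block of $\cO G$ with an abelian defect group $D$. Let $\bG^*$ be dual to $\bG$, and let $s\in G^*$ be a semisimple $\ell'$-element such that $b$ lies in $\cE_\ell(G,s)$ \cite{BM89}.

\subsection{Reduction to strictly quasi-isolated blocks}\label{ss:reduction}
The element $s$ is \emph{strictly quasi-isolated} if no proper $F$-stable Levi subgroup of $\bG^*$ contains $C^\circ_{\bG^*}(s)C_{G^*}(s)$.

Suppose that this fails. Let $\bM^*$ be the smallest $F$-stable Levi subgroup containing that product, and let $\bM\subset\bG$ be dual to it. By \cite[Theorem 7.7]{BDR} (see also \cite{Ru}), $b$ is splendidly Rickard equivalent to a block $b'$ in $\cE_\ell(M,s)$. Such an equivalence preserves defect groups, fusion systems and K\"ulshammer--Puig classes \cite{BP}. These data determine the source algebra of a block with normal defect group \cite[Theorem 6.14.1]{Li}. So the Brauer correspondents of $b$ and $b'$ are splendidly Morita equivalent, and the conclusion of Theorem A for $b'$ implies it for $b$.

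The hypotheses of Theorem A pass to $\bM$. Indeed, the fundamental group of $[\bM,\bM]$ embeds in that of $[\bG,\bG]$, and a classical group without components of type ${}^3\!D_4$ has no Levi subgroup with such a component.

\subsection{The centralizer of the defect group}
In this subsection the hypotheses of Theorem A hold, $s$ is strictly quasi-isolated, and $d$ is the order of $q$ modulo $\ell$.

We index by $j$ the $F$-orbits of simple components of $\bG$. Let $m_j$ be the length of the $j$-th orbit, and let $\delta_j$ be the order of the diagram automorphism that $F^{m_j}$ induces on one of its members. Then $4\delta_j$ is prime to $\ell$. Let $s_j$ be the image of $s$ in the corresponding adjoint simple factor of $\bG^*$, and let $r_j$ be its order. Then $s_j$ is strictly quasi-isolated for $F^{m_j}$.

\begin{lemma}\label{lem:order}
We have $q^{4m_j}\equiv1\pmod{r_j}$ for all $j$. Moreover, $\ell$ does not divide $|Z(\bG_{\mathrm{sc}})^F|$, where $\bG_{\mathrm{sc}}$ is the simply connected cover of $[\bG,\bG]$.
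\end{lemma}

\begin{proof}
We use Bonnaf\'e's classification of quasi-isolated elements \cite{Bon}. Outside type $A$ it gives $r_j\leqslant6$, which implies the congruence. In those types the centre of the simply connected group has order prime to $\ell$, because $\ell$ is odd and good.

Now consider a factor of type $A_{n-1}$, and write $r=r_j$. Put $u=q^{m_j}$ in the split case and $u=-q^{m_j}$ otherwise. We follow the convention $\GL_n(-q)=\mathrm U_n(q)$. Then $r\mid n$, and $s_j\in\PGL_n$ is the image of a matrix whose eigenvalues are the $r$-th roots of unity, each with multiplicity $n/r$. Taking commutators with this matrix identifies the component group of $C(s_j)$ with the group of $r$-th roots of unity, on which $F^{m_j}$ acts as the $u$-th power. Put $r'=\gcd(r,u-1)$. The Levi subgroup $C^\circ(s_j^{r'})$ then contains $C^\circ(s_j)$ and the rational points of $C(s_j)$. So it is the whole group, and $r\mid u-1$. This proves the congruence.

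Suppose that $\ell$ divides $|Z(\SL_n(u))|=\gcd(n,u-1)$. Since $\ell\nmid r$, we have $\ell\mid n/r$. The image of $\SL_n(u)$ in $G$ is normal, and $b$ covers a block of this image with abelian defect groups. Lift it to a block of $\SL_n(u)$, and cover that by a block of $\GL_n(u)$. The latter is labelled by a lift $\tilde s$ of $s_j$ of order prime to $\ell$. Since $\ell\mid u-1$, a Sylow $\ell$-subgroup of $C_{\GL_n(u)}(\tilde s)$ is a defect group \cite{FS}. This centralizer is a product of groups $\GL_{n/r}(u^i)$. Hence a defect group of the block of $\SL_n(u)$ contains a Sylow $\ell$-subgroup of some $\SL_{n/r}(u^i)$.

That Sylow subgroup may be taken to contain an $\ell$-cycle and $\mathrm{diag}(\xi,\xi^{-1},1,\dots,1)$, with $\xi$ of order $\ell$. Their commutator is non-trivial, and it is not scalar if $\ell\geqslant5$. The kernel of $\SL_n(u)\to G$ is central, and it has order prime to $3$ if $\ell=3$. In either case the image of the defect group is non-abelian, which is a contradiction.
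\end{proof}

By Lemma \ref{lem:order}, the groups $(Z(\bG)/Z(\bG)^\circ)^F$ and $(Z(\bG^*)/Z(\bG^*)^\circ)^F$ have order prime to $\ell$. The same then holds for every $F$-stable Levi subgroup $\bM$ in place of $\bG$. As $\ell$ is good, for every $\ell$-element $t\in M$ the group $C^\circ_\bM(t)$ is a Levi subgroup containing $C_M(t)$ \cite[Proposition 13.16]{CE}. By induction on the number of generators, $C_\bG^\circ(Q)$ is a Levi subgroup containing $C_G(Q)$ for every $Q\leqslant D$. In particular $\bL=C^\circ_\bG(D)$ is a Levi subgroup, and $D\leqslant Z(\bL)^\circ$.

\begin{lemma}\label{lem:dsplit}
The Levi subgroup $\bL$ is $d$-split.
\end{lemma}

\begin{proof}
Let $(D,e)$ be a maximal $b$-subpair. By \cite[Theorem 3.2]{BM89}, we may assume that $s\in L^*$ and that $e$ lies in $\cE_\ell(L,s)$. Choose $\chi\in\Irr(e)\cap\cE(L,s)$, and dual $F$-stable maximal tori $\bT\subset\bL$ and $\bT^*\subset\bL^*$ with $s\in\bT^*$.

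Let $V_j\subset V$ be spanned by the coroots of the $j$-th orbit of components. On $V_j$, the map $\varphi^{4m_j\delta_j}$ acts as an element of the Weyl group of that orbit. Let $w_j$ be the $\ell$-part of this element, and put $w=\prod_jw_j$. Then $w$ commutes with $\varphi$ and permutes the roots of $\bL$. So it is represented by an $\ell$-element $n\in N_G(\bT)$ that normalizes $\bL$, and hence also $D$.

We claim that $n$ fixes $\chi$. Take a regular embedding $\bG\subset\widehat\bG$, and put $\widehat\bL=\bL Z(\widehat\bG)$. Choose a rational lift $\hat s$ of $s$ of order prime to $\ell$, and $\hat\chi\in\cE(\widehat L,\hat s)$ lying over $\chi$. Each $w_j$ is a power of $\varphi^{4m_j}$ on $V_j$, and $s$ is $F$-fixed. So Lemma \ref{lem:order} shows that $w$ fixes the image of $\hat s$ in the adjoint group. Thus $w(\hat s)\hat s^{-1}$ is central. Its order divides the order of $w$ and is prime to $\ell$, so $w(\hat s)=\hat s$.

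The automorphism dual to $n$ therefore acts on the connected group $C_{\widehat\bL^*}(\hat s)$. On each $F$-orbit of simple components of this group, it induces a power of the diagram automorphism induced by $F$. Hence it acts on each finite simple factor as a product of inner, diagonal and field automorphisms. Such automorphisms fix all unipotent characters \cite[Theorem 2.5]{Ma}. Jordan decomposition for groups with connected centre is equivariant under automorphisms \cite[Theorem 3.1]{CS}, so $n$ fixes $\hat\chi$.

The number of constituents of $\hat\chi|_L$ divides $|C_{\bL^*}(s):C^\circ_{\bL^*}(s)|$, and so is prime to $\ell$. Hence the $\ell$-element $n$ fixes one of them. Its action commutes with the transitive action of $\widehat L/L$, so it fixes them all. This proves the claim.

It follows that $n\in N_G(D,e)$. Since $N_G(D,e)/L$ is an $\ell'$-group, $n\in L$. So $w$ acts trivially on $\mathfrak z=Y(Z(\bL)^\circ)\otimes\RR$, and $\varphi^{m_j}$ has order prime to $\ell$ on $\mathfrak z\cap V_j$.

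Let $\bL_1\supset\bL$ be the $d$-split Levi subgroup whose roots are those vanishing on the $\zeta$-eigenspace of $\varphi$ in $\mathfrak z_\CC$. Then $\zeta$ is not an eigenvalue of $\varphi$ on the cocharacters of the torus $\mathbf S=Z(\bL)^\circ/Z(\bL_1)^\circ$. The cocharacter space of $\mathbf S$ is a direct sum over $j$, and the $j$-th summand is a sum of $m_j$ subspaces that $\varphi$ permutes cyclically. Thus $|S|=\prod_jf_j(q^{m_j})$, where $f_j$ is the characteristic polynomial of $\varphi^{m_j}$ on one of these subspaces.

Suppose that $\ell$ divides $|S|$. Then $\ell\mid\Phi_c(q^{m_j})$ for some cyclotomic factor $\Phi_c$ of some $f_j$. As $\ell\nmid c$, the integer $c$ is the order of $q^{m_j}$ modulo $\ell$, which is also the order of $\zeta^{m_j}$. So $f_j(\zeta^{m_j})=0$, and $\zeta$ is an eigenvalue of $\varphi$ on the $j$-th summand. This is a contradiction.

Therefore $D\leqslant Z(\bL_1)^\circ$. Hence $\bL_1\subset C^\circ_\bG(D)=\bL$, and $\bL=\bL_1$ is $d$-split.
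\end{proof}

\subsection{Proofs of Theorems A and B}

\begin{proof}[Proof of Theorem A]
By \S\ref{ss:reduction} and induction on $\dim\bG$, we may assume that $s$ is strictly quasi-isolated. Lemma \ref{lem:dsplit} and the paragraph preceding it verify the hypotheses of Theorem C. So $\cO Gb$ is splendidly Rickard equivalent to $\cO N_G(D,e)e$. Induction from $N_G(D,e)$ to $N_G(D)$ is a splendid Morita equivalence between the latter block and the Brauer correspondent of $b$.
\end{proof}

\begin{proof}[Proof of Theorem B]
For odd $\ell$ this is a case of Theorem A. Let $\ell=2$, so that $q$ is odd. Since $s$ has odd order, $C_{\bG^*}(s)$ is a Levi subgroup $\bM^*$. By \S\ref{ss:reduction} we may replace $b$ by a block in $\cE_2(M,s)$. As $s$ is central in $\bM^*$, this block is the twist of a unipotent $2$-block of $M$ by a linear character. The only unipotent $2$-block of $M$ is the principal block \cite[Theorem 21.14]{CE}. Hence $M$ has abelian Sylow $2$-subgroups.

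The group $M$ is a product of general linear, unitary, symplectic and special orthogonal groups. If $\bM$ is not a torus, then $M$ contains $\SL_2(q')$ or $\SO_3(q')\cong\PGL_2(q')$ for some odd $q'$. These groups have non-abelian Sylow $2$-subgroups. So $\bM$ is a torus, and the block is its own Brauer correspondent.
\end{proof}

\begin{thebibliography}{BM97}

\bibitem[AB]{AB} J. L. Alperin and M. Brou\'e, Local methods in block theory, Ann. of Math. 110 (1979).

\bibitem[BP]{BP} R. Boltje and P. Perepelitsky, $p$-permutation equivalences between blocks of group algebras, arXiv:2007.09253.

\bibitem[Bon]{Bon} C. Bonnaf\'e, Quasi-isolated elements in reductive groups, Comm. Algebra 33 (2005).

\bibitem[BDR]{BDR} C. Bonnaf\'e, J.-F. Dat and R. Rouquier, Derived categories and Deligne--Lusztig varieties II, Ann. of Math. 185 (2017).

\bibitem[BR03]{BR03} C. Bonnaf\'e and R. Rouquier, Cat\'egories d\'eriv\'ees et vari\'et\'es de Deligne--Lusztig, Publ. Math. IH\'ES 97 (2003).

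\bibitem[BR06]{BR06} C. Bonnaf\'e and R. Rouquier, Coxeter orbits and modular representations, Nagoya Math. J. 183 (2006).

\bibitem[Bo]{Bo} S. Bouc, R\'esolutions de foncteurs de Mackey, Proc. Sympos. Pure Math. 63 (1998).

\bibitem[Br]{Br} M. Brou\'e, Isom\'etries parfaites, types de blocs, cat\'egories d\'eriv\'ees, Ast\'erisque 181--182 (1990).

\bibitem[BM89]{BM89} M. Brou\'e and J. Michel, Blocs et s\'eries de Lusztig dans un groupe r\'eductif fini, J. Reine Angew. Math. 395 (1989).

\bibitem[BM97]{BM97} M. Brou\'e and J. Michel, Sur certains \'el\'ements r\'eguliers des groupes de Weyl et les vari\'et\'es de Deligne--Lusztig associ\'ees, Progr. Math. 141 (1997).

\bibitem[CE]{CE} M. Cabanes and M. Enguehard, \emph{Representation theory of finite reductive groups}, Cambridge Univ. Press, 2004.

\bibitem[CS]{CS} M. Cabanes and B. Sp\"ath, Equivariance and extendibility in finite reductive groups with connected center, Math. Z. 275 (2013).

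\bibitem[CR]{CR} J. Chuang and R. Rouquier, Derived equivalences for symmetric groups and $\mathfrak{sl}_2$-categorification, Ann. of Math. 167 (2008).

\bibitem[DM]{DM} F. Digne and J. Michel, \emph{Representations of finite groups of Lie type}, Cambridge Univ. Press, 1991.

\bibitem[DM14]{DM14} F. Digne and J. Michel, Parabolic Deligne--Lusztig varieties, Adv. Math. 257 (2014).

\bibitem[DMR]{DMR} F. Digne, J. Michel and R. Rouquier, Cohomologie des vari\'et\'es de Deligne--Lusztig, Adv. Math. 209 (2007).

\bibitem[DR]{DR} O. Dudas and R. Rouquier, Coxeter orbits and Brauer trees III, J. Amer. Math. Soc. 27 (2014).

\bibitem[DVV]{DVV} O. Dudas, M. Varagnolo and E. Vasserot, Categorical actions on unipotent representations of finite classical groups, arXiv:1603.00742.

\bibitem[Et]{Et} A. Eteve, On the Brou\'e--Digne--Michel conjectures: disjointness of the cohomology groups, arXiv:2611.16017.

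\bibitem[FS]{FS} P. Fong and B. Srinivasan, The blocks of finite general linear and unitary groups, Invent. Math. 69 (1982).

\bibitem[HN]{HN} X. He and S. Nie, Minimal length elements of finite Coxeter groups, Duke Math. J. 161 (2012).

\bibitem[HL]{HL} R. B. Howlett and G. I. Lehrer, On Harish-Chandra induction and restriction for modules of Levi subgroups, J. Algebra 165 (1994).

\bibitem[LLZ]{LLZ} P. Li, Y. Liu and J. Zhang, Categorical actions and derived equivalences for finite odd-dimensional orthogonal groups, arXiv:2111.03698.

\bibitem[LSZ]{LSZ} P. Li, P. Shan and J. Zhang, Categorical action for finite classical groups and its applications: characteristic 0, arXiv:2311.15229.

\bibitem[Li]{Li} M. Linckelmann, \emph{The block theory of finite group algebras, Vol. II}, Cambridge Univ. Press, 2018.

\bibitem[LY]{LY} G. Lusztig and Z. Yun, Endoscopy for Hecke categories, character sheaves and representations, Forum Math. Pi 8 (2020).

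\bibitem[Ma]{Ma} G. Malle, Extensions of unipotent characters and the inductive McKay condition, J. Algebra 320 (2008).

\bibitem[Pu]{Pu} L. Puig, Alg\`ebres de source de certains blocs des groupes de Chevalley, Ast\'erisque 181--182 (1990).

\bibitem[Ri94]{Ri94} J. Rickard, Finite group actions and \'etale cohomology, Publ. Math. IH\'ES 80 (1994).

\bibitem[Ri96]{Ri96} J. Rickard, Splendid equivalences: derived categories and permutation modules, Proc. London Math. Soc. 72 (1996).

\bibitem[Rou]{Rou} R. Rouquier, Block theory via stable and Rickard equivalences, in \emph{Modular representation theory of finite groups}, de Gruyter, 2001.

\bibitem[Ru]{Ru} L. Ruhstorfer, Jordan decomposition for the Alperin--McKay conjecture, arXiv:2010.04499.

\end{thebibliography}

\end{document}
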